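\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Mean}{\operatorname*{Mean}}

\begin{document}

\title{\textbf{Asymptotically sharp convergence for fractional Schr\"odinger means and general dispersive equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $a>0$, we prove that the critical Sobolev exponent for almost everywhere convergence of $e^{it(-\Delta)^{a/2}}f$ tends to $\frac12\min\{a,1\}$ as the dimension tends to infinity. The classical sufficient conditions of Cowling, Sj\"olin and Vega are therefore asymptotically sharp for all orders. We also find the limiting exponent along every sequence of times, and we extend the results to all asymptotically homogeneous symbols whose Hessian has large rank. The counterexamples come from an exact construction over finite fields, which we carry to Euclidean space through class field towers.
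\end{abstract}

\section{Introduction}

Let $a>0$. The fractional Schr\"odinger equation
\begin{equation}
\begin{cases}
i\partial_t u+(-\Delta)^{a/2}u=0, & x\in\R^N,\ t\in\R,\\
u(x,0)=f(x)
\end{cases}
\end{equation}
is solved by
\begin{equation}
e^{it(-\Delta)^{a/2}}f(x)=(2\pi)^{-N}\int_{\R^N}e^{ix\cdot\xi+it|\xi|^a}\hat f(\xi)\,d\xi .
\end{equation}
Carleson's problem asks for the infimum $s(N,a)$ of those $s\ge0$ such that the solution tends to $f$ almost everywhere as $t\to0$, for all $f\in H^s(\R^N)$. In every dimension, $s(N,a)\le a/2$ by Cowling \cite{Cow}, and $s(N,a)\le1/2$ for $a>1$ by Sj\"olin \cite{Sj} and Vega \cite{V}. The wave case is classical: $s(N,1)=1/2$. For $a=2$ the answer is $\frac{N}{2(N+1)}$. This is due to Carleson \cite{C} and Dahlberg--Kenig \cite{DK} when $N=1$, and to Bourgain \cite{B16}, Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ} when $N\ge2$. The endpoint is treated in the recent preprints \cite{O1}. The first indication that $1/2$ is the correct limit for $a=2$ was Bourgain's proof \cite{B13} that $s(N,2)\to1/2$ as $N\to\infty$.

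Much less is known for other orders. Cho--Ko \cite{CK} proved $s(N,a)\le\frac{N}{2(N+1)}$ for $a>1$, and the question of a matching counterexample is recorded as open in \cite{CS}. For general $a$, the necessary conditions that we have found in the literature are the one-dimensional ones: $s\ge1/4$ for $a>1$ \cite{Sj}, and $s\ge a/4$ for $0<a<1$ \cite{W}. Arithmetic counterexamples have been built for certain polynomial symbols by An--Chu--Pierce \cite{ACP}, Eceizabarrena--Ponce-Vanegas \cite{EPV} and Chu--Pierce \cite{CP}. For $\xi_1^k+\dots+\xi_N^k$, the lower bound in \cite{ACP} tends to $\frac14+\frac1{4(k-1)}$ as $N\to\infty$. Rogers--Vargas--Vega \cite{RVV} and Chu \cite{Chu} reach $1/2$ for symbols that are affine along a line. None of these constructions applies to $|\xi|^a$ for general $a$.

The same gap appears when $t$ runs through a sequence $\{t_n\}\in\ell^{r,\infty}$, that is, when $\#\{n:t_n>b\}\lesssim b^{-r}$. Following Sj\"olin--Str\"omberg \cite{SS} and Dimou--Seeger \cite{DS}, Li--Wang--Yan \cite{LWY} and Cho--Ko--Koh--Lee \cite{CKKL} proved convergence for $a>1$ and
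\begin{equation}\label{LWY}
s>\min\Big\{\frac a2\cdot\frac{r}{\frac{N+1}{N}r+1},\ \frac{N}{2(N+1)}\Big\}.
\end{equation}
The sharpness of \eqref{LWY} is shown in \cite{LWY} only for $a=2$, using a specially built sequence. The case $0<a<1$, $N\ge2$ is listed there as open, both for sequences and for continuous time.

In this paper we determine all of these exponents in the limit of large dimension. We treat the fractional means first and general symbols afterwards. Throughout, $\bar a=\min\{a,1\}$.

\subsection{Convergence for fractional Schr\"odinger means}

\begin{thm}\label{main}
There is an absolute constant $C$ such that, for all $a>0$ and $N\ge2$,
\begin{equation}
\frac{\bar a}{2}\Big(1-\frac{C}{(\log N)^{1/6}}\Big)\le s(N,a)\le\frac{\bar a}{2}.
\end{equation}
\end{thm}

The new part is the lower bound. It follows from a result about an arbitrary sequence $E=\{t_n\}\subset(0,1)$ tending to zero. Let $\NN_E(\lambda)$ be the largest size of a $\lambda^{-a}$-separated subset of $E$ that lies in an interval of length $\lambda^{\bar a-a}$. Put
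\begin{equation}
s_E=\limsup_{\lambda\to\infty}\frac{\log\NN_E(\lambda)}{2\log\lambda}\in\Big[0,\frac{\bar a}{2}\Big].
\end{equation}
This number depends on $E$ and $a$, but not on the dimension.

\begin{thm}\label{seq}
There is an absolute constant $C$ such that the following holds for all $a>0$, $N\ge2$ and $E$.

\textup{(i)} If $s>s_E$, then
\[
\Big\|\sup_n|e^{it_n(-\Delta)^{a/2}}f|\Big\|_{L^2(B(0,1))}\lesssim\|f\|_{H^s},
\]
and $e^{it_n(-\Delta)^{a/2}}f\to f$ almost everywhere for all $f\in H^s(\R^N)$.

\textup{(ii)} If $0\le s<s_E-C\bar a(\log N)^{-1/6}$, then there is $f\in H^s(\R^N)$ such that
\[
\limsup_{n\to\infty}|e^{it_n(-\Delta)^{a/2}}f|=\infty
\]
on a set of positive measure.
\end{thm}

Part (i) is the elementary bound, close to those in \cite{SS,DS}. Part (ii) says that in high dimensions no sequence allows much more.

\begin{cor}\label{power}
Let $a,r>0$. As $N\to\infty$, the critical exponent for the sequence $t_n=(n+1)^{-1/r}$, and the critical exponent for the whole class $\ell^{r,\infty}$, both tend to
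\[
s_0=\min\Big\{\frac a2\cdot\frac r{r+1},\ \frac12\Big\}.
\]
\end{cor}

To see this, let $b=\lambda^{-a/(r+1)}$. A sequence in $\ell^{r,\infty}$ has $O(b^{-r})$ terms above $b$, and $[0,b]$ contains $O(\lambda^ab)$ points that are $\lambda^{-a}$-separated. Hence $s_E\le s_0$. The gaps of $(n+1)^{-1/r}$ in $[0,b]$ are $O(\lambda^{-a})$, so $s_E=s_0$ for this sequence.

\begin{rem}
Thus \eqref{LWY} and the bound of \cite{CK} are asymptotically sharp for every $a>1$, and the open case $0<a<1$ of \cite{LWY} is settled asymptotically. We do not find the exact exponent in any fixed dimension, and we make no claim that the rate $(\log N)^{-1/6}$ is optimal.
\end{rem}

Let us describe the difficulty. Write a solution as $\sum_\tau u_\tau(x)e^{it\tau}$, where $-\Delta u_\tau=\tau^{2/a}u_\tau$. The supremum in $t$ is as large as possible when
\[
u_\tau(x)=h(x)e^{i\tau\vartheta(x)},
\]
because all the terms then line up at $t=-\vartheta(x)$. But $e^{-i\tau\vartheta}\Delta(he^{i\tau\vartheta})$ is a polynomial in $\tau$ of degree at most two. For smooth $h$ and $\vartheta$, this ideal situation can therefore occur only when $a=1$ or $a=2$.

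The next theorem shows that, with many variables and a small power loss, quadratic forms can nevertheless reproduce any given power of $\tau$. It is the core of the paper. We write $\Mean_x$ for the limit of averages over large balls.

\begin{thm}\label{key}
For every integer $J\ge4$, there are an integer $m\le\exp(CJ^6)$ and real quadratic forms $Q_1,\dots,Q_J$ on $\R^m$ with the following property. Let $R\ge R_0(J)$, and let $\TT\subset[0,R]$ be nonempty and $1$-separated. Then there are a finite set $\Omega\subset\R^m$, real numbers $\tau_\omega=O_J(1)$ and $\kappa_0,\dots,\kappa_J=O_J(\log R)$, and coefficients with $\sum_{\omega\in\Omega}|c_\omega|^2=1$, such that
\begin{equation}\label{pinned}
|\omega|^2=\kappa_0,\qquad Q_j(\omega)=\tau_\omega^j+\kappa_j\qquad(\omega\in\Omega,\ 1\le j\le J)
\end{equation}
and
\begin{equation}\label{large}
\Mean_{x\in\R^m}\ \max_{t\in\TT}\Big|\sum_{\omega\in\Omega}c_\omega e^{i(x\cdot\omega+tR^{-2/J}\tau_\omega)}\Big|^2\gtrsim R^{-3/J}\,\#\TT .
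\end{equation}
\end{thm}

The left side of \eqref{large} is trivially at most $\#\TT$. The starting point of the proof is that the quadratic obstruction disappears over a finite field, once the dimension is a power of the size of the field.

\begin{lem}\label{finite}
Let $\F$ be a finite field of characteristic $p>J$, and let $\chi$ be a nontrivial additive character of $\F$. Let $1\le j\le J$ and $\nu\ge3(\#\F)^{J+1}$. There are a function $h:\F^{2\nu}\to\mathbb C$, not identically zero, and a function $\vartheta:\F^{2\nu}\to\F$ with the following property. For every $\tau\in\F$, the Fourier transform of $h\cdot\chi(\tau\vartheta)$ is supported in
\[
\{(\xi,\eta)\in\F^\nu\times\F^\nu:\ \xi\cdot\eta=\tau^j\}.
\]
\end{lem}

A single finite field gives only a bounded gain in a bounded dimension. We multiply about $\log R$ such gains without raising the dimension, by working in number fields of large degree and bounded root discriminant in which a fixed set of primes has small residue fields. Such fields were used by Lenstra \cite{Len} in coding theory, and more recently in the disproof of the Erd\H{o}s unit distance conjecture \cite{O2}. The idea of turning local gains into a power gain in this way comes from those works. The cheap restriction to a sphere $|\omega|^2=\kappa_0$ in many variables goes back to Bourgain \cite{B13}.

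\subsection{Related generalizations}

Radial symmetry is not essential. Let $P$ be a real continuous function on $\R^N$ which, for large $|\xi|$, has the form
\begin{equation}\label{symbol}
P=P_0+P_1,\qquad |\partial^\beta P_1(\xi)|\le C_\beta|\xi|^{a'-|\beta|}.
\end{equation}
Here $P_0$ is smooth on $\R^N\setminus\{0\}$ and positively homogeneous of degree $a>0$, and $a'<a$. This class contains all real polynomials of positive degree.

\begin{thm}\label{general}
For each $\epsilon>0$ there is an integer $N_\epsilon$, depending only on $\epsilon$, with the following property. Suppose that $P$ satisfies \eqref{symbol} and that the Hessian of $P_0$ has rank at least $N_\epsilon$ at some point $\xi_0\neq0$. Then, for every $E$ and every $0\le s<s_E-\epsilon$, there is $f\in H^s(\R^N)$ with
\[
\limsup_{n\to\infty}|e^{it_nP(D)}f|=\infty
\]
on a set of positive measure. In particular, convergence as $t\to0$ fails for $s<\bar a/2-\epsilon$.

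In the other direction, let $P$ satisfy \eqref{symbol}, and assume that $a\le1$ or that $\nabla P_0$ has no zeros on $\R^N\setminus\{0\}$. Then convergence along $E$ holds for $s>s_E$.
\end{thm}

For example, the critical exponent of $\xi_1^k+\dots+\xi_N^k$ tends to $1/2$ for every $k\ge2$. Some hypothesis on the rank is needed, since the exponent of $\xi_1^k$ is $1/4$ in every dimension. The table lists the limits of the critical exponents as $N\to\infty$.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c|c}
\hline
\textbf{Symbol} & \textbf{$t\to0$} & \textbf{$\{t_n\}\in\ell^{r,\infty}$} & \textbf{A given $E$}\\
\hline
$|\xi|^a$, $0<a<1$ & $\frac a2$ & $\frac a2\frac r{r+1}$ & $s_E$\\
$|\xi|^a$, $a>1$ & $\frac12$ & $\min\{\frac a2\frac r{r+1},\frac12\}$ & $s_E$\\
Order $a>1$, $\nabla P_0\ne0$, Hessian rank $\to\infty$ & $\frac12$ & $\min\{\frac a2\frac r{r+1},\frac12\}$ & $s_E$\\
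\hline
\end{tabular}
\end{center}

\textbf{Conventions}: $A\lesssim B$ means $A\le CB$, where $C$ may depend on fixed data such as $N$, $P$, $s$ and $J$, but never on $\lambda$, $R$ or the degree of a number field. Constants in bounds for $m$ are absolute. The dual $\widehat A$ of a discrete abelian group $A$ carries Haar probability measure. For finitely supported $w$ on $A$, we write $\widehat w(x)=\sum_\omega w(\omega)x(\omega)$.

\section{Proof of Theorem \ref{main} and Theorem \ref{seq}}\label{sec2}

In this section we assume Theorem \ref{key}. Until the last step, $P$ is any symbol satisfying \eqref{symbol}. Let $\lambda$ be large, and put
\[
R=\lambda^{\bar a},\qquad T=\lambda^{-a}R,\qquad B=B(0,1),\qquad w(x)=(1+|x|)^{-N-1}.
\]
Fix $\psi\in C_c^\infty$ supported in $\{1/4\le|\xi|\le4\}$ and equal to $1$ on $\{1/2\le|\xi|\le2\}$. Let $S_t=\psi(D/\lambda)e^{itP(D)}$. For $|t|\le T$, all derivatives of $tP(\lambda\xi)$ are $O(R)=O(\lambda)$ on the support of $\psi$. Integration by parts then shows that the kernel of $S_t$ is $O(w)$ outside a fixed ball. Hence there is a fixed ball $B'$ such that
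\begin{equation}\label{local}
|S_tF(x)|\le|S_t(1_{B'}F)(x)|+C\|F\|_{L^2(w)},\qquad x\in B,\ |t|\le T.
\end{equation}

$\bullet$ \textbf{The sufficient conditions.}
Let $\hat f$ be supported in $\{\lambda/2\le|\xi|\le2\lambda\}$, and put $u(t)=e^{itP(D)}f$. By the fundamental theorem of calculus, the supremum of $|u|$ over a time interval of length $\lambda^{-a}$ has $L^2(\R^N)$ norm $O(\|f\|_2)$. If $I$ has length $T$, then $E\cap I$ is covered by $2\NN_E(\lambda)$ such intervals. So
\begin{equation}\label{oneint}
\Big\|\sup_{t\in E\cap I}|u|\Big\|_2^2\lesssim\NN_E(\lambda)\|f\|_2^2 .
\end{equation}
If $a\le1$, we may take $I=[0,1]$.

If $a>1$ and $\nabla P_0\ne0$, we apply \eqref{local} with $F=u(t')$ for $t'\in I$, and then \eqref{oneint} to the localized data. This gives
\[
\int_B\sup_{t\in E\cap I}|u|^2\lesssim\NN_E(\lambda)\|u(t')\|_{L^2(w)}^2.
\]
We average over $t'\in I$ and sum over a partition of the line into intervals $I$. The local smoothing estimate $\int_\R\|u(t)\|^2_{L^2(w)}dt\lesssim\lambda^{1-a}\|f\|_2^2$ (see \cite{KPV}) now yields
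\[
\int_B\sup_{t\in E}|u|^2\lesssim\NN_E(\lambda)\|f\|_2^2 .
\]
Low frequencies are trivial. Summing over dyadic $\lambda$ proves the maximal estimate for $s>s_E$, and convergence follows by density. This proves Theorem \ref{seq}(i) and the last assertion of Theorem \ref{general}. The same argument with $(0,1)$ in place of $E$ gives the upper bound in Theorem \ref{main}.

$\bullet$ \textbf{Reduction to exponential sums.}

\begin{lem}\label{mean}
Let $s\ge0$. Suppose that $\sup_n|e^{it_nP(D)}f|<\infty$ almost everywhere for every $f\in H^s$. Let $E'\subset E\cap[t_0,t_0+T]$ and $\Xi\subset\{1/2\le|\xi|\le2\}$ be finite. Then
\begin{equation}\label{meanineq}
\Mean_{x\in\R^N}\ \max_{t\in E'}\Big|\sum_{\xi\in\Xi}c_\xi e^{i(\lambda x\cdot\xi+(t-t_0)P(\lambda\xi))}\Big|^2\lesssim\lambda^{2s}\log\lambda\sum_{\xi\in\Xi}|c_\xi|^2 ,
\end{equation}
with a constant independent of $\lambda$, $t_0$, $E'$ and $\Xi$.
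\end{lem}

\begin{proof}
Let $Mf=\sup_n|e^{it_nP(D)}f|$. By Banach's principle, $M$ is continuous in measure on $B$. Since $H^s$ is a Hilbert space, Nikishin's theorem (\cite{Nik}, \cite[Chapter VI]{GR}) provides a set $G\subset B$ of positive measure such that
\[
|\{x\in G:Mf>\alpha\}|\lesssim\alpha^{-2}\|f\|_{H^s}^2\qquad(\alpha>0).
\]
If $\hat f$ is supported in $B(0,4\lambda)$, we also have $Mf\lesssim\lambda^{N/2}\|f\|_2$. Therefore $\int_G(Mf)^2\lesssim\lambda^{2s}\log\lambda\,\|f\|_2^2$.

Let $F=\sum c_\xi e^{i\lambda x\cdot\xi}$, so that the sum in \eqref{meanineq} is $S_{t-t_0}F$. Apply the last estimate to $f=S_{-t_0}(1_{B'}F)$ and use \eqref{local}. We obtain
\[
\int_G\max_{t\in E'}|S_{t-t_0}F|^2\lesssim\lambda^{2s}\log\lambda\,\|F\|_{L^2(w)}^2 .
\]
Replace $F$ by $F(\cdot+x_0)$ and take the mean in $x_0$.
\end{proof}

$\bullet$ \textbf{Placing the frequencies on the surface.}

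\begin{lem}\label{place}
Let $J$ and $m$ be as in Theorem \ref{key}, and let $A\ge1$. Suppose that a real function $\Phi$ satisfies
\begin{equation}\label{radial}
|\Phi(\zeta)-\Phi(0)\mp g(|\zeta|^2)|\le A|\zeta|^{2J+2}\qquad(\zeta\in\R^{m+1},\ |\zeta|\le1/A),
\end{equation}
where $g(y)=y+g_2y^2+\dots+g_Jy^J$ and $|g_i|\le A$. Let $R\ge R_0(J,A)$, and let $\TT\subset[0,R]$ be nonempty and $1$-separated. Then there are a finite set $Z\subset B(0,R^{-1/(2J)})$ and coefficients with $\sum_{\zeta\in Z}|c_\zeta|^2=1$ such that
\[
\Mean_{x\in\R^{m+1}}\ \max_{t\in\TT}\Big|\sum_{\zeta\in Z}c_\zeta e^{i(x\cdot\zeta+t\Phi(\zeta))}\Big|^2\gtrsim R^{-3/J}\,\#\TT .
\]
\end{lem}

\begin{proof}
By conjugating and replacing $x$ by $-x$, we may assume the upper sign in \eqref{radial}. Choose $\tilde g(y)=y+\dots$ of degree at most $J$ with $g(\tilde g(y))=y+O(y^{J+1})$. Its coefficients are bounded in terms of $J$ and $A$. Put $\gamma=R^{-2/J}$ and expand
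\[
\tilde g\big(\gamma(\log^2R+\tau)\big)=\sum_{j=0}^Jb_j\tau^j .
\]
Then $b_0=(1+o(1))\gamma\log^2R$, and $b_j=O(\gamma)$ for $j\ge1$. For a large constant $\Lambda=\Lambda(J,A)$, the form
\[
\gamma\Lambda|\omega|^2+\sum_{j=1}^Jb_jQ_j(\omega)
\]
is positive definite. Write it as $|\mathsf M\omega|^2$ with an invertible matrix $\mathsf M$.

Take $\Omega$, $\tau_\omega$ and $c_\omega$ from Theorem \ref{key}. By \eqref{pinned}, on $\Omega$ we have
\[
|\mathsf M\omega|^2=\kappa+\sum_{j=1}^Jb_j\tau_\omega^j,
\]
where $\kappa=O(\gamma\log R)$ does not depend on $\omega$. In particular $\kappa<b_0$, and we may set $\zeta(\omega)=(\mathsf M\omega,\sqrt{b_0-\kappa})$. Then
\[
|\zeta(\omega)|^2=\tilde g\big(\gamma(\log^2R+\tau_\omega)\big)\lesssim\gamma\log^2R .
\]
Since $(\gamma\log^2R)^{J+1}=o(R^{-2})$, \eqref{radial} gives
\[
\Phi(\zeta(\omega))=\Phi(0)+\gamma\log^2R+\gamma\tau_\omega+O(R^{-2}).
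\]
Without the last term, the desired estimate is \eqref{large}, after a linear change of the variable $x$. The last term changes each phase by $O(R^{-1})$. By Parseval's identity for each $t\in\TT$, the maximum of the resulting error has mean square $O(R^{-2}\#\TT)$, which is negligible.
\end{proof}

$\bullet$ \textbf{Conclusion.}
Let $P(\xi)=|\xi|^a$. We may assume that $N$ is large, since Theorem \ref{seq}(ii) is otherwise empty for a large $C$. Choose $J\gtrsim(\log N)^{1/6}$ with $m+2\le N$. Let $\xi_0=e_N$ and $\iota\zeta=\sqrt{2/a}\,(\zeta,0)$ for $\zeta\in\R^{m+1}$. The function
\begin{equation}\label{Phi}
\Phi(\zeta)=\lambda^{-a}P\big(\lambda(\xi_0+\iota\zeta)\big)
\end{equation}
equals $(1+\frac2a|\zeta|^2)^{a/2}$, so it satisfies \eqref{radial}.

Suppose that the hypothesis of Lemma \ref{mean} holds for some $s\ge0$. Choose a $\lambda^{-a}$-separated set $E'\subset E\cap[t_0,t_0+T]$ with $\NN_E(\lambda)$ elements. Apply Lemma \ref{place} with $\TT=\lambda^a(E'-t_0)$, and then Lemma \ref{mean} with $\Xi=\xi_0+\iota Z$. The two means agree, because $x\mapsto\lambda\iota^{T}x$ maps $\R^N$ onto $\R^{m+1}$. Thus
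\[
\lambda^{-3\bar a/J}\NN_E(\lambda)\lesssim\lambda^{2s}\log\lambda
\]
for all large $\lambda$, and so
\begin{equation}\label{final}
s\ge s_E-\frac{3\bar a}{2J}.
\end{equation}
For smaller $s$, some $f\in H^s$ has $\sup_n|e^{it_nP(D)}f|=\infty$ on a set of positive measure. Each term is finite almost everywhere, so the upper limit is infinite almost everywhere on this set. This proves Theorem \ref{seq}(ii). Taking $t_n=(n+1)^{-1/r}$ and letting $r\to\infty$ gives the lower bound in Theorem \ref{main}. \qed

\section{A finite field model: Lemma \ref{finite}}

We will construct a set $Z\subset\F^\nu$, vector fields $v_0,v_1:Z\to\F^\nu$ and a function $\Theta:Z\to\F$ with the following property. Put $v_\tau=v_0+\tau v_1$. For all $z\in Z$ and $\tau,s\in\F$, the point $z'=z+sv_\tau(z)$ satisfies
\begin{equation}\label{lines}
z'\in Z,\qquad v_\tau(z')=v_\tau(z),\qquad\Theta(z')=\Theta(z)+s\tau^{j-1}.
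\end{equation}
Thus the directions through a point depend affinely on $\tau$, while the slope of $\Theta$ along them is $\tau^{j-1}$. For $j\ge3$, no differentiable function on $\R^\nu$ behaves in this way.

$\bullet$ \textbf{A group of truncated series.}
Let $\mathfrak A$ be the free associative unital $\F$-algebra on letters $e_\alpha$, $\alpha\in\F$, modulo all words of length greater than $J$. Since $J<p$, the exponentials $\exp(\mu e_\alpha)$, $\mu\in\F$, are defined. Let $G$ be the group that they generate.

The homomorphism $\mathfrak A\to\F[X]/(X^{J+1})$ that sends each letter to $X$ maps $g\in G$ to $\exp(\tau(g)X)$. Here $\tau:G\to(\F,+)$ is a homomorphism with $\tau(\exp(\mu e_\alpha))=\mu$.

Let $\mathcal D_\beta$ be the derivation of $\mathfrak A$ that multiplies each word by the number of times $e_\beta$ occurs in it. Put $\Psi_\beta(g)=(\mathcal D_\beta g)g^{-1}$. Then
\begin{equation}\label{cocycle}
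\Psi_\beta(gg')=\Psi_\beta(g)+g\Psi_\beta(g')g^{-1},\qquad
\Psi_\beta(\exp(\mu e_\alpha))=
\begin{cases}\mu e_\alpha,&\beta=\alpha,\\0,&\beta\ne\alpha.\end{cases}
\end{equation}
For $g\in G$ and $\alpha\in\F$, define two vectors in $\F\times\mathfrak A^{\F}$:
\[
z(g,\alpha)=\Big(\alpha,\ \big((\alpha-\beta)\Psi_\beta(g)\big)_{\beta\in\F}\Big),\qquad
v(g)=\Big(1,\ \big(\Psi_\beta(g)\big)_{\beta\in\F}\Big).
\]
This space has dimension at most $3(\#\F)^{J+1}$, so we regard it as a subspace of $\F^\nu$. Let $Z$ be the set of all $z(g,\alpha)$. Clearly
\begin{equation}\label{straight}
z(g,\alpha+s)=z(g,\alpha)+sv(g).
\end{equation}

$\bullet$ \textbf{The points determine the cosets.}
We claim that
\begin{equation}\label{coset}
z(g,\alpha)=z(g',\alpha')\iff\alpha=\alpha'\ \text{ and }\ g'=g\exp(\mu e_\alpha)\ \text{ for some }\mu\in\F .
\end{equation}
By \eqref{cocycle}, right multiplication by $\exp(\mu e_\alpha)$ changes only $\Psi_\alpha$. This component is multiplied by zero in $z(g,\alpha)$, so the right side of \eqref{coset} implies the left.

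Conversely, assume the left side. Then $\alpha=\alpha'$, and $\Psi_\beta(g)=\Psi_\beta(g')$ for $\beta\ne\alpha$. By \eqref{cocycle}, the element $g''=g^{-1}g'$ satisfies $\mathcal D_\beta g''=0$ for $\beta\ne\alpha$. The integers $1,\dots,J$ are invertible in $\F$, so $g''$ involves only the letter $e_\alpha$. It is therefore fixed by the endomorphism of $\mathfrak A$ that sends all the other letters to zero. That endomorphism maps $G$ onto $\{\exp(\mu e_\alpha):\mu\in\F\}$, and the claim follows.

By \eqref{coset}, for each $z\in Z$ and $\tau\in\F$ there is exactly one pair $(g,\alpha)$ with $z(g,\alpha)=z$ and $\tau(g)=\tau$. Define $v_\tau(z)=v(g)$. If $g_0$ corresponds to $\tau=0$, then $g=g_0\exp(\tau e_\alpha)$. By \eqref{cocycle}, $v_\tau(z)=v_0(z)+\tau v_1(z)$, where the only nonzero entry of $v_1(z)$ is $g_0e_\alpha g_0^{-1}$, in the slot $\alpha$. The first two assertions of \eqref{lines} follow from \eqref{straight}.

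$\bullet$ \textbf{The function $\Theta$.}
For $j=1$, take $\Theta(z(g,\alpha))=\alpha$. For $j\ge2$, let $\ell_\beta(g)$ be $(j-1)!$ times the sum of the coefficients in $g$ of the words of length $j-1$ that end in $e_\beta$. Put
\[
\Theta(z(g,\alpha))=\sum_{\beta\in\F}(\alpha-\beta)\ell_\beta(g).
\]
Right multiplication by $\exp(\mu e_\alpha)$ does not change the coefficient of a word ending in $e_\beta$ when $\beta\ne\alpha$. So $\Theta$ is well defined, by \eqref{coset}. Sending each letter to $X$ shows that $\sum_\beta\ell_\beta(g)=\tau(g)^{j-1}$. This gives the last assertion of \eqref{lines}.

$\bullet$ \textbf{The Fourier transform.}
For $(y,z)\in\F^\nu\times Z$, put
\[
h(y,z)=\chi(y\cdot v_0(z)),\qquad\vartheta(y,z)=y\cdot v_1(z)+\Theta(z),
\]
and let both functions vanish when $z\notin Z$. Summing first in $y$, we find that the Fourier transform of $h\cdot\chi(\tau\vartheta)$ at $(\xi,\eta)$ is a constant multiple of
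\[
\sum_{z\in Z:\ v_\tau(z)=\xi}\chi\big(\tau\Theta(z)-\eta\cdot z\big).
\]
By \eqref{lines}, the translation $z\mapsto z+s\xi$ permutes the set of summation and multiplies each term by $\chi(s(\tau^j-\xi\cdot\eta))$. As $s$ is arbitrary, the sum vanishes unless $\xi\cdot\eta=\tau^j$. \qed

\section{A counterexample: Theorem \ref{key}}

We begin with two lemmas. Let $\Gamma$ and $A$ be countable abelian groups, and let $c:\Gamma\times A\to\mathbb C$ be nonzero and finitely supported. Define
\[
\widehat c(\theta,x)=\sum_{\tau,\omega}c(\tau,\omega)\theta(\tau)x(\omega),\qquad
c^*(x)=\sup_{\theta\in\widehat\Gamma}|\widehat c(\theta,x)|,\qquad
\GG(c)=\frac{\|c^*\|_{L^2(\widehat A)}^2}{\|c\|_2^2}.
\]
We call $\GG(c)$ the gain of $c$.

\begin{lem}\label{gain}
\textup{(a)} If the support of $c$ is divided into $n$ parts, then the restriction of $c$ to one of the parts has gain at least $\GG(c)/n$.

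\textup{(b)} Let $A$ be finite, let $\pi:\tilde A\to A$ be a surjective homomorphism, and let $S\subset\tilde A$ contain exactly one point of each fibre. Let $U\subset\tilde A$ be finite and nonempty. Then $\tilde c(\tau,\omega)=c(\tau,\pi\omega)1_{U+S}(\omega)$ satisfies
\[
\GG(\tilde c)\ge\frac{\#U}{\#(U+S+S)}\,\GG(c).
\]
\end{lem}

\begin{proof}
(a) If $c_i$ are the restrictions, then
\[
\|c^*\|_2\le\sum_i\|c_i^*\|_2\le\max_i\GG(c_i)^{1/2}\,n^{1/2}\|c\|_2 .
\]

(b) Regard $\widehat A$ as a finite subgroup of the dual of $\tilde A$. The function $1_U*1_S$ is supported in $U+S$, and its sum over each fibre of $\pi$ is $\#U$. Hence, for $x_0\in\widehat A$,
\[
\#U\cdot\widehat c(\theta,x_0)=\int\widehat{\tilde c}(\theta,x_0x)\,\overline{\widehat{1_U}(x)\widehat{1_S}(x)}\,dx .
\]
By the Cauchy--Schwarz inequality,
\[
\#U\cdot c^*(x_0)^2\le\int\tilde c^*(x)^2\,|\widehat{1_S}(x_0^{-1}x)|^2\,dx .
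\]
By orthogonality, the average of $|\widehat{1_S}(x_0^{-1}x)|^2$ over $x_0\in\widehat A$ is $\#S=\#A$. So
\[
\#U\,\|c^*\|_2^2\le\#A\,\|\tilde c^*\|_2^2 .
\]
If $V$ is the part of a fibre that lies in $U+S$, then $V+S$ has exactly $\#V\cdot\#A$ elements and lies in $U+S+S$. Therefore $\#A\,\|\tilde c\|_2^2\le\#(U+S+S)\|c\|_2^2$. The last two inequalities give the claim.
\end{proof}

\begin{lem}\label{tower}
For every $k\ge2$ there is a number $\delta>1$, with $\delta^2\in\mathbb Z$ and $\log\delta\lesssim k\log k$, that has the following property. Let $p_1,\dots,p_k$ be any primes greater than $\delta^2$, and let $d\ge2$ be a power of $2$. Then there is a totally real field $K$ of degree $d$ and discriminant $\delta^d$ in which each $p_i$ is unramified, with residue fields of size at most $p_i^2$.
\end{lem}

\begin{proof}
We use the Golod--Shafarevich theorem with prescribed splitting (see \cite{Roq} and \cite[Section 5]{TV}), in the following form. Let $F$ be a real quadratic field, and let $\Sigma$ be a finite set of its prime ideals. Suppose that the class group of $F$, modulo the classes of $\Sigma$, has $2$-rank greater than $2+2\sqrt{\#\Sigma+3}$. Then the maximal pro-$2$ extension of $F$ that is unramified at all places, including the real ones, and completely split at $\Sigma$ is infinite.

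Let $F$ be generated by the square root of the product of the first $10k$ primes, and let $\delta^2$ be its discriminant. By genus theory, its class group has $2$-rank at least $10k-2$. Let $\Sigma$ consist of the primes above $p_1,\dots,p_k$, so that $\#\Sigma\le2k$. Since $8k-2>2+2\sqrt{2k+3}$, the extension is infinite. An infinite pro-$2$ group has open subgroups of index $2^i$ for every $i$. The corresponding fields have the stated properties.
\end{proof}

We now prove Theorem \ref{key}.

$\bullet$ \textbf{Choice of parameters.}
Let $k=60J^4$, take $\delta$ from Lemma \ref{tower}, and put $Y=50\cdot2^k\delta^2$. By Bertrand's postulate there are distinct primes $p_1,\dots,p_k$ in $(Y,Y^2]$. Let $q$ be their product, and let $l$ be the least integer with $2^{l-1}\ge q$. Then $q\ge Y^k$ and $l\le Y$. Put
\[
\nu=Y^{4J+5},\qquad m=2\nu lJ,\qquad H=8\delta m .
\]
Then $m\le Y^{4J+7}\le\exp(CJ^6)$ and $H\le Y^{4J+8}$. Since $J\ge4$,
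\begin{equation}\label{loss}
50\sqrt\delta\,(5m^2H^2)^{J+1}\le Y^{(16J+31)(J+1)+1}\le Y^{30J^2}\le q^{1/(2J^2)} .
\end{equation}
Write a point of $\R^m$ as $\omega=(\xi_{j,i},\eta_{j,i})$, where $1\le j\le J$, $0\le i<l$ and $\xi_{j,i},\eta_{j,i}\in\R^\nu$. Define
\begin{equation}\label{Qj}
Q_j(\omega)=\sum_{0\le i,i'<l}[2^{i+i'}]\ \xi_{j,i}\cdot\eta_{j,i'},
\end{equation}
where $[\,\cdot\,]$ is the residue modulo $q$ in $\{0,\dots,q-1\}$. All of these objects depend only on $J$.

Given a large $R$, choose a power of two $d\ge2$ and a real number $L$ with
\begin{equation}\label{dL}
(2L)^d=R^{1-2/J},\qquad q^{1/(2J)}\le2L\le q^{1/J}.
\end{equation}
This is possible because doubling $d$ halves $\log(2L)$. Note that $d\lesssim\log R$. Let $K$ be the field of degree $d$ from Lemma \ref{tower}, and let $\OO$ be its ring of integers. We fix one embedding $K\subset\R$, so that $\OO^m\subset\R^m$.

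$\bullet$ \textbf{Counting algebraic integers.}
The $d$ embeddings $\sigma$ make $\OO$ a lattice in $\R^d$ of covolume $\delta^{d/2}$. We use the normalized norms
\[
\|\alpha\|_\infty=\max_\sigma|\sigma\alpha|,\qquad
\|\alpha\|_2=\Big(\frac1d\sum_\sigma|\sigma\alpha|^2\Big)^{1/2},\qquad
\|\alpha\|_1=\frac1d\sum_\sigma|\sigma\alpha| .
\]
A nonzero integer has $\|\alpha\|_1\ge1$, by the inequality of arithmetic and geometric means. Comparing volumes gives
\begin{equation}\label{count}
\#\{\alpha\in\OO:\|\alpha\|_1\le\varrho\}\le(2\varrho+1)^d .
\end{equation}
For a lattice in a normed space of dimension $D$, let $U(\varrho)$ be the set of its points of norm at most $\varrho$. A maximal $\varrho$-separated subset of $U(2\varrho)$ has at most $5^D$ points, so
\begin{equation}\label{double}
\#U(2\varrho)\le5^D\,\#U(\varrho).
\end{equation}
Let
\[
\Gamma=\{\tau\in\OO:\|\tau\|_\infty\le L\}.
\]
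Some cube of side $L$ contains at least $L^d\delta^{-d/2}$ lattice points, and their differences lie in $\Gamma$. Together with \eqref{dL} and \eqref{double}, this gives
\begin{equation}\label{Gamma}
\#\Gamma\ge R^{1-2/J}(2\sqrt\delta)^{-d},\qquad\#(\Gamma+\Gamma)\le5^d\,\#\Gamma .
\end{equation}

Next, every point of $\R^d$ lies within $\delta/2$ of $\OO$ in the norm $\|\cdot\|_2$; compare \cite{BF}. Indeed, the dual lattice is the inverse different. Its nonzero elements have field norm at least $\delta^{-d}$ in absolute value, and hence Euclidean length at least $\sqrt d/\delta$. Banaszczyk's theorem \cite{Ban} says that the covering radius of a lattice in $\R^d$, multiplied by the length of a shortest nonzero dual vector, is at most $d/2$. This proves the assertion.

It follows that each class modulo $q\OO$ has a representative with $\|\alpha\|_2\le q\delta/2$. Also, each $\alpha\in\OO$ can be written as $\alpha_0+2\alpha'$, where $\alpha_0,\alpha'\in\OO$, $\|\alpha_0\|_2\le\delta$ and $\|\alpha'\|_2\le(\|\alpha\|_2+\delta)/2$. Iterating $l-1$ times, we see that each class modulo $q\OO$ contains an element
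\begin{equation}\label{digits}
\sum_{i=0}^{l-1}2^i\alpha_i,\qquad\alpha_i\in\OO,\quad\|\alpha_i\|_2\le2\delta .
\end{equation}

$\bullet$ \textbf{The model modulo $q$.}
The ring $\OO/q\OO$ is a product of finite fields. Each has characteristic greater than $J$ and size at most $Y^4$. So Lemma \ref{finite} applies to each factor, with our value of $\nu$, for each $1\le j\le J$.

Let $A=(\OO/q\OO)^{2\nu J}$, with points $(\xi_j,\eta_j)_{1\le j\le J}$. Take the tensor product of the functions in Lemma \ref{finite} over all the factors and all $j$. We obtain functions
\[
u_\tau(x)=h(x)\theta_x(\tau),\qquad x\in\widehat A,\ \tau\in\OO .
\]
Here $h\not\equiv0$, and each $\theta_x$ is a character of $\OO$. The Fourier coefficients of $u_\tau$ vanish unless $\xi_j\cdot\eta_j\equiv\tau^j\pmod q$ for every $j$.

Define $c_1$ on $\OO\times A$ by letting $c_1(\tau,\cdot)$ be the Fourier coefficients of $u_\tau$ for $\tau\in\Gamma$, and zero otherwise. Then $c_1^*=\#\Gamma\,|h|$ and $\|c_1\|_2^2=\#\Gamma\,\|h\|_2^2$. Hence
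\[
\GG(c_1)=\#\Gamma .
\]

$\bullet$ \textbf{Lifting to small integers.}
Define $\pi:\OO^m\to A$ by
\[
\xi_j=\sum_i2^i\xi_{j,i},\qquad\eta_j=\sum_i2^i\eta_{j,i}\pmod q .
\]
Give $\OO^m$ the norm $\max_n\|\omega_n\|_2$, where $\omega_1,\dots,\omega_m$ are the coordinates of $\omega$. By \eqref{digits}, $\pi$ is onto, and there is a set of representatives $S\subset U(2\delta)$.

Put $\varrho_i=4\delta(m+i)$ for $0\le i\le m$, so that $\varrho_m=2\varrho_0=H$. By \eqref{double} with $D=md$, some $i<m$ satisfies $\#U(\varrho_{i+1})\le5^d\,\#U(\varrho_i)$. Apply Lemma \ref{gain}(b) with $U=U(\varrho_i)$, noting that $U+S+S\subset U(\varrho_{i+1})$. We obtain a function $c_2$ on $\OO\times\OO^m$ with $\GG(c_2)\ge5^{-d}\#\Gamma$. By \eqref{Qj}, every $(\tau,\omega)$ in its support satisfies
\[
\tau\in\Gamma,\qquad\max_n\|\omega_n\|_2\le H,\qquad Q_j(\omega)\equiv\tau^j\pmod q\quad(1\le j\le J).
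\]

$\bullet$ \textbf{From congruences to equalities.}
Consider $(\tau,\omega)$ in the support of $c_2$. The coefficients of $Q_j$ are less than $q$, and $\|\alpha\beta\|_1\le\|\alpha\|_2\|\beta\|_2$. So $\|Q_j(\omega)\|_1\le qm^2H^2$. Also $\|\tau^j\|_1\le L^J\le q$. Therefore the $J+1$ algebraic integers
\[
\sum_{n=1}^m\omega_n^2,\qquad\frac{Q_1(\omega)-\tau}{q},\quad\dots,\quad\frac{Q_J(\omega)-\tau^J}{q}
\]
all have $\|\cdot\|_1\le m^2H^2+1$. By \eqref{count}, this tuple takes at most $(5m^2H^2)^{d(J+1)}$ values.

By Lemma \ref{gain}(a), we can restrict $c_2$ to a set on which the tuple is constant, so that the restriction $c$ satisfies
\begin{equation}\label{gainc}
\GG(c)\ge5^{-d}(5m^2H^2)^{-d(J+1)}\,\#\Gamma .
\end{equation}
Let $\Omega$ be the set of $\omega$ that occur in the support of $c$. The value of $Q_1(\omega)$ determines the corresponding $\tau=\tau_\omega$, and \eqref{pinned} holds with constants $\kappa_0,\dots,\kappa_J$. In our fixed real embedding, $|\tau_\omega|\le L\le q$ and $|\omega_n|\le H\sqrt d$. Hence $\kappa_j=O_J(d)=O_J(\log R)$.

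$\bullet$ \textbf{From characters to real times.}
Put $\gamma=R^{-2/J}$ and $\theta_t(\tau)=e^{it\gamma\tau}$. The difference of two distinct elements of $\Gamma$ has field norm at least $1$ in absolute value, so it has real absolute value at least $(2L)^{-d}$. By \eqref{dL}, $\gamma\Gamma$ is an $R^{-1}$-separated subset of $[-1,1]$.

For a sum $G(t)=\sum_{\tau\in\Gamma}b_\tau e^{it\gamma\tau}$, the mean value theorem for exponential sums \cite{MV} gives
\[
\int_{-1}^{R+1}(|G|^2+|G'|^2)\,dt\lesssim R\sum_\tau|b_\tau|^2.
\]
Since $\TT$ is $1$-separated, the same bound holds for $\sum_{t\in\TT}|G(t)|^2$. Thus the function $\phi=|\widehat{1_\Gamma}|^2/\#\Gamma$ on $\widehat\OO$ satisfies
\begin{equation}\label{sieve}
\sum_{t\in\TT}\phi(\theta\theta_t)\lesssim R\qquad(\theta\in\widehat\OO),
\end{equation}
with an absolute constant.

Fix $x$ in the dual of $\OO^m$. Let $F(\theta)=\widehat c(\theta,x)$, and let $|F|$ attain its maximum at $\theta_*$. The function $1_{\Gamma+\Gamma}*1_\Gamma/\#\Gamma$ equals $1$ on $\Gamma$, because $\Gamma=-\Gamma$. So
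\[
F(\theta_*)=\frac1{\#\Gamma}\int F(\theta_*\theta)\,\overline{\widehat{1_{\Gamma+\Gamma}}(\theta)\widehat{1_\Gamma}(\theta)}\,d\theta .
\]
We apply the Cauchy--Schwarz inequality with \eqref{Gamma}, then the invariance of Haar measure, and then \eqref{sieve}:
\begin{align*}
c^*(x)^2&\le5^d\int|F(\theta_*\theta)|^2\phi(\theta)\,d\theta
=\frac{5^d}{\#\TT}\sum_{t\in\TT}\int|F(\theta_*\theta\theta_t)|^2\phi(\theta\theta_t)\,d\theta\\
&\lesssim\frac{5^dR}{\#\TT}\int\max_{t\in\TT}|\widehat c(\theta\theta_t,x)|^2\,d\theta .
\end{align*}
Integrating in $x$, we find one character $\theta$ for which
\[
\int\max_{t\in\TT}|\widehat c(\theta\theta_t,x)|^2\,dx\gtrsim5^{-d}\,\frac{\#\TT}{R}\,\GG(c)\,\|c\|_2^2 .
\]
Set $c_\omega=\theta(\tau_\omega)c(\tau_\omega,\omega)/\|c\|_2$. Since $\OO^m\to\R^m$ is injective, Weyl's criterion shows that the characters $\omega\mapsto e^{ix\cdot\omega}$, $x\in\R^m$, are equidistributed in the dual of $\OO^m$. The Haar integral in $x$ may therefore be replaced by $\Mean_{x\in\R^m}$. By \eqref{Gamma} and \eqref{gainc}, the left side of \eqref{large} is at least a constant multiple of
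\[
\#\TT\cdot R^{-2/J}\big(50\sqrt\delta\,(5m^2H^2)^{J+1}\big)^{-d}.
\]
By \eqref{loss} and \eqref{dL}, the last factor is at least $(2L)^{-d/J}\ge R^{-1/J}$. This proves \eqref{large}, and with it Theorem \ref{key}. \qed

\section{A counterexample for Theorem \ref{general}}

The sufficient condition was proved in Section \ref{sec2}. For the counterexample, we make the Taylor polynomial of the symbol radial on a subspace. We use the following Dvoretzky type theorem. Its even case is due to Dol'nikov--Karasev \cite{DoK}, and its odd case goes back to Birch \cite{Bi} (see also \cite{DoK}).

\emph{For all positive integers $i$ and $n$ there is $n'$ with the following property. Every real homogeneous polynomial of degree $i$ on a Euclidean space of dimension at least $n'$ restricts, on some subspace of dimension $n$, to zero if $i$ is odd, and to a multiple of $|\zeta|^i$ if $i$ is even.}

Fix $J\ge4$ with $3/(2J)\le\epsilon$, and let $m$ be as in Theorem \ref{key}. Apply the quoted theorem successively in the degrees $1,3,4,5,\dots,2J+1$. We obtain a number $N'$, depending only on $J$, such that any forms of these degrees on a Euclidean space of dimension $N'$ have the stated shape on a common subspace of dimension $m+1$. Put $N_\epsilon=2N'$.

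By homogeneity, we may assume that $|\xi_0|=1$. The Hessian of $P_0$ at $\xi_0$ is definite on some subspace $V$ of dimension $N'$. By \eqref{symbol}, the functions $P_\lambda(\xi)=\lambda^{-a}P(\lambda\xi)$ converge to $P_0$ near $\xi_0$, together with all their derivatives. So for large $\lambda$, and with a fixed choice of sign, the form $\pm\frac12\nabla^2P_\lambda(\xi_0)$ defines a Euclidean norm on $V$. It is comparable to the standard norm, uniformly in $\lambda$.

Apply the choice of $N'$ to the Taylor forms of $P_\lambda$ at $\xi_0$, using this norm. Let $\iota:\R^{m+1}\to V$ be an isometry onto the resulting subspace. The map $\iota$ depends on $\lambda$, but it is uniformly bounded. By Taylor's theorem, the function $\Phi$ in \eqref{Phi} satisfies \eqref{radial}, with $A$ independent of $\lambda$.

The conclusion of Section \ref{sec2} now applies without change. If the maximal function along $E$ is finite almost everywhere for all $f\in H^s$, then \eqref{final} holds, and hence $s\ge s_E-\epsilon$. Finally, $s_E\to\bar a/2$ for $t_n=(n+1)^{-1/r}$ as $r\to\infty$. This gives the assertion for continuous time. \qed

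\end{document}
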